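# Factorization and classification of unitary elliptic solutions of the quantum dynamical Yang–Baxter equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard elliptic solutions of the quantum Yang–Baxter equation, and of its dynamical version, arise from trigonometric ones as connection matrices of the quantum Knizhnik–Zamolodchikov equation. We prove a converse for all solutions that are unitary for real values of the spectral parameter. These solutions are in bijection with periodic families of trigonometric solutions, and the bijection is given by an infinite product. No Lie algebra, classical limit or bound on multiplicities is assumed. We deduce that, in every dimension, a generic regular symmetric unitary elliptic R-matrix of vertex type is a tensor product of fused eight-vertex R-matrices.

## 0. Introduction

**0.1.** Belavin and Drinfeld [BD] proved that a nondegenerate classical r-matrix for a simple Lie algebra is rational, trigonometric or elliptic, and they listed the elliptic ones. Etingof and Varchenko [EV1] obtained the corresponding result for the classical dynamical Yang–Baxter equation on a Cartan subalgebra. They also observed that the elliptic solution is a trigonometric solution for the affine Lie algebra, summed over the roots [EV1, Section 4.6].

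Both classifications start from a given Lie algebra. The quantum Yang–Baxter equation,

$$\check R_1(w)\check R_2(zw)\check R_1(z)=\check R_2(z)\check R_1(zw)\check R_2(w),\tag{0.1}$$

comes with no Lie algebra and no small parameter.

**0.2.** Elliptic solutions of (0.1) were found by Baxter [Ba] and Belavin [Be]. Elliptic solutions of its dynamical, or face, version were found in [ABF], [JMO], [F].

Frenkel and Reshetikhin [FR] discovered that connection matrices of the quantum Knizhnik–Zamolodchikov (qKZ) equation are elliptic solutions of face type. Frønsdal [Fr] and Jimbo, Konno, Odake and Shiraishi [JKOS] obtained solutions of both types by twisting a quantum affine algebra with an infinite product of R-matrices; see also [Ko].

In the opposite direction, solutions have been classified for two-dimensional spaces [Kr], [CL], and for quasiclassical dynamical R-matrices of $gl_n$ type [EV2]. Two questions remain in general.

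1. Does every elliptic solution come from trigonometric ones?
2. What are the elliptic solutions of vertex type?

We consider these questions for solutions that are unitary operators when $z$ is real. This is the condition satisfied by factorized scattering matrices, and it makes the associated spin chain Hamiltonian self-adjoint. It is stronger than the relation $\check R(1/z)\check R(z)=1$, which is also often called unitarity.

**0.3.** Theorem 1.1 answers the first question for all unitary solutions, of vertex or face type, with arbitrary weight multiplicities. It gives a bijection between unitary elliptic solutions and periodic families of unitary trigonometric solutions.

When the poles lie on one circle modulo periods, as in the models of [Ba] and [ABF], the family reduces to a single trigonometric solution. The elliptic solution is then the connection matrix of its qKZ equation. In particular, it exists for every value of the nome and has a trigonometric limit (Theorem 1.2).

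Theorem 1.3 answers the second question for regular symmetric solutions with generic anisotropy. All of them are tensor products of fused eight-vertex R-matrices. The algebra $U_q(\widehat{sl}_2)$ is not assumed; it is constructed in the proof.

**0.4.** The theorems are stated in Chapter 1. Theorems 1.1 and 1.2 are proved in Chapter 2, and Theorem 1.3 in Chapter 3.

Following Birkhoff's approach to the inverse problem for $q$-difference equations [Bi], we factorize $\check R(z)$ on circles. The factorization exists by a positivity argument of the kind used in inverse scattering [Z]. The difficulty is to show that the middle factor again satisfies (0.1). The obstruction is the second Chern number of a vector bundle on a toric surface. This number is nonnegative for each choice of circles. A calculation in algebraic $K_2$ shows that its average over all choices is zero, so it vanishes.

The resulting product resembles the factorization into wall R-matrices in [OS]. In Chapter 3 we extract Chevalley generators from R-matrices by the method of [FRT].

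**0.5.** Non-unitary solutions, such as Belavin's for $n\ge3$, are not covered. Theorem 1.3 also excludes roots of unity, and hence free fermion models, although Theorems 1.1 and 1.2 have no such restriction. These questions are recorded in the Appendix.

## 1. Statement of the results

### 1.1. Unitary elliptic R-matrices

Let $I$ be a set. Let $V_{ab}$, $a,b\in I$, be finite-dimensional Hilbert spaces, such that for each $a$ only finitely many $V_{ab}$ are nonzero. Set

$$V^n_{ab}=\bigoplus V_{aa_1}\otimes V_{a_1a_2}\otimes\dots\otimes V_{a_{n-1}b}.$$

An *operator on $V^n$* is a collection of operators on the finite-dimensional blocks $V^n_{ab}$. All analytic statements are understood block by block. If $X$ is an operator on $V^2$, then $X_i$ denotes its action on the factors $i,i+1$. If $A$ is an operator on $V^1$, then $A_i$ denotes its action on the $i$-th factor.

Fix a unitary operator $A$ on $V^1$ and a *nome* $p=e^{-\omega}$, $\omega>0$.

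**Definition.** A *unitary elliptic R-matrix* is a meromorphic function $\check R(z)$ on $\mathbb C^*$, with values in operators on $V^2$, satisfying the following conditions.

1. Equation (0.1) holds on $V^3$, and $\check R(1/z)\check R(z)=1$.
2. $\check R(z)$ is unitary for $z>0$.
3. $\check R(z/p)=A_2\check R(z)A_1^{-1}$.

By analytic continuation, condition 2 gives

$$\check R(\bar z)^*\check R(z)=1.\tag{1.1}$$

Given condition 1, it is equivalent to $\check R(z)$ being Hermitian on the unit circle.

**Remark.** If $I$ is a point, we get R-matrices of *vertex type* on a single space $V$. A dynamical R-matrix fits the definition when $I$ is an orbit of the dynamical shifts and the $V_{ab}$ are the weight spaces [F]. A scalar factor $c$ with $|c|=1$ may be allowed in condition 3: replace $I$ by $I\times\mathbb Z$, and $A$ by $c^nA$ on the $n$-th level. With this convention, the normalized weights of [Ba] and the restricted weights of [ABF] are examples. Here the nome and the crossing parameter are real, and the weights are taken in real symmetric form.

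### 1.2. Trigonometric families

**Definition.** A *trigonometric family* is a collection of rational functions $T^x(z)$, $x\in\mathbb R$, with values in operators on $V^2$, satisfying the following conditions.

(T1) $T^x(z)$ is unitary for real $z$, and all its poles on $\mathbb P^1$ lie on the unit circle.

(T2) $T^{-x}(1/z)T^x(z)=1$, and

$$T^y_1(w)T^{x+y}_2(zw)T^x_1(z)=T^x_2(z)T^{x+y}_1(zw)T^y_2(w).\tag{1.2}$$

(T3) If $x'\ne x$ is close enough to $x$, then $T^{x'}$ is constant. It equals $T^x(0)$ for $x'<x$ and $T^x(\infty)$ for $x'>x$.

(T4) $T^{x+\omega}(z)=A_2T^x(z)A_1^{-1}$.

On each block, $T^x$ is constant for all $x$ outside a discrete periodic set. Define

$$W^a(z)=T^a(0)^{-1}T^a(e^{-a}z),\qquad J^x(z)=\prod_{a>x}W^a(z),\tag{1.3}$$

where $a$ increases from left to right. Since $A$ is unitary, $W^a(z)=1+O(e^{-a})$ locally uniformly in $z$. Hence the product converges to a meromorphic function on $\mathbb C$.

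### 1.3. The factorization theorem

**Theorem 1.1.** *The formula*

$$\check R(z)=J^0(1/z)^{-1}\,T^0(z)\,J^0(z)\tag{1.4}$$

*defines a bijection from trigonometric families to unitary elliptic R-matrices.*

**Theorem 1.2.**

1. *Unitary elliptic R-matrices whose poles lie on the circles $|z|\in p^{\mathbb Z}$ correspond bijectively to rational solutions $T(z)$ of (0.1) that satisfy (T1) and*

$$T(1/z)T(z)=1,\qquad [T(z),A_1A_2]=0,\qquad T(\infty)=A_2T(0)A_1^{-1}.\tag{1.5}$$

2. *Such an R-matrix is, up to the factors $A_i^{\log z/\omega}$, the connection matrix of the qKZ equation*

$$\Psi(z)=A_1T(0)^{-1}T(pz)\,\Psi(pz).\tag{1.6}$$

3. *Such an R-matrix belongs to a family of unitary elliptic R-matrices defined for all $0<p<1$, which tends to $T(z)$ as $p\to0$.*

Theorem 1.1 is proved in Sections 2.1–2.6, and Theorem 1.2 in Section 2.7.

### 1.4. Classification of solutions of vertex type

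Let $q$ be a nonzero complex number that is not a root of unity. The algebra $U_q$ is $U_q(\widehat{sl}_2)$ at level zero. It has generators $E_i,F_i$, $i=0,1$, and $L_1=L_0^{-1}=L$. The relations are the $q$-Serre relations and

$$L_iE_iL_i^{-1}=q^2E_i,\qquad L_iF_iL_i^{-1}=q^{-2}F_i,\qquad [E_i,F_j]=\delta_{ij}(L_i-L_i^{-1}).$$

The coproduct is

$$\Delta E_i=E_i\otimes1+L_i\otimes E_i,\qquad \Delta F_i=F_i\otimes L_i^{-1}+1\otimes F_i,\qquad \Delta L=L\otimes L.$$

For a module $M$, let $M(\zeta)$ be its twist by $E_i\mapsto\zeta E_i$, $F_i\mapsto\zeta^{-1}F_i$. Let $M^{(m)}$ be its twist by the $m$-th power of the automorphism exchanging the indices $0$ and $1$.

We use the following consequences of the results of Chari and Pressley [CP]. Let $M,M'$ be simple finite-dimensional modules. For generic $\zeta$, the module $M(\zeta)\otimes M'$ is simple and isomorphic to $M'\otimes M(\zeta)$. These tensor products determine $M$ and $M'$, up to tensoring with the one-dimensional module on which $L=-1$.

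Write the isomorphism as $PR_{M,M'}(\zeta)$, where $P$ is the flip. It is unique up to a scalar, and we choose $R_{M,M'}$ rational and invertible at $\zeta=0$. Set

$$J_M(\zeta)=\prod_{m\ge1}R_{M^{(m)},M}(0)^{-1}R_{M^{(m)},M}(p^m\zeta),$$

$$B_M(\zeta;p)=J_M(1/\zeta)^{-1}\,PR_{M,M}(\zeta)\,J_M(\zeta).$$

Up to a scalar factor, $B_M$ is the R-matrix of the elliptic algebra $\mathcal A_{q,p^2}(\widehat{sl}_2)$ on $M\otimes M$. For the standard two-dimensional module it is Baxter's eight-vertex R-matrix [Fr], [JKOS]. We call $B_M$ a *fused eight-vertex R-matrix*.

Now let $\check R$ be a unitary elliptic R-matrix of vertex type on $V\otimes V$, with a scalar factor allowed in condition 3. We call it *regular* if $\check R(1)=1$, and *symmetric* if it commutes with $P$.

Let $\Gamma$ be the group generated by the ratios of eigenvalues of each operator $PT^x(0)$, $x\in\mathbb R$. We call $\check R$ *generic* if $\Gamma$ is torsion-free. For Baxter's solution $\Gamma=q^{\mathbb Z}$, so this means that $q$ is not a root of unity.

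**Theorem 1.3.** *Let $\check R$ be a generic regular symmetric unitary elliptic R-matrix of vertex type. Then there is a decomposition of Hilbert spaces $V=M_1\otimes\dots\otimes M_s$ such that*

$$\check R(z)=\varphi(z)\bigotimes_{j=1}^sB_{M_j}(z^{k_j};p_j).$$

*Here $\varphi$ is a scalar function, $k_j$ is a positive integer, $0<p_j<1$, and $M_j$ is a simple module over $U_{q_j}$, where $|q_j|=1$ and $q_j$ is not a root of unity.*

Theorem 1.3 is proved in Chapter 3.

## 2. Proof of Theorems 1.1 and 1.2

In Sections 2.1–2.5, $\check R$ is a unitary elliptic R-matrix. We work on one block of $V^3$, of dimension $N$. It involves finitely many blocks of $V^2$. A number $x\in\mathbb R$ is a *wall* if $\check R$ has a pole on the circle $|z|=e^x$ in one of these blocks. The set of walls is discrete, periodic and stable under $x\mapsto-x$. By (1.1), $\check R$ is invertible on all other circles.

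### 2.1. Factorization on a circle

**Lemma 2.1.** *If $x$ is not a wall, the vector bundle on $\mathbb P^1$ glued by $\check R(z)$ along $|z|=e^x$ is trivial.*

*Proof.* A section is a pair of holomorphic functions $f_0,f_\infty$ on the inner and outer discs, with $f_\infty=\check Rf_0$. By (1.1), the function $\langle f(\bar z),f(z)\rangle$ is well defined and holomorphic on $\mathbb P^1$, hence constant. If $f$ vanishes at one point, this constant is zero. Then $f$ vanishes on the real line, so $f=0$.

Thus the bundle has no summand of positive degree. The same argument applies to the dual bundle. $\square$

**Proposition 2.2.** *For every $x\in\mathbb R$ there is a unique factorization*

$$\check R(z)=J_-^x(z)\,T^x(e^{-x}z)\,J^x(z)\tag{2.1}$$

*into meromorphic functions on $\mathbb C^*$ with the following properties.*

1. *$J^x$ is holomorphic and invertible for $|z|\le e^x$, and $J^x(0)=1$.*
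2. *$J^x_-$ is holomorphic and invertible for $|z|\ge e^x$, and $J_-^x(\infty)=1$.*
3. *$T^x$ is rational, and is holomorphic and invertible on $\mathbb P^1$ off the unit circle.*

*Proof.* If $x$ is not a wall, existence follows from Lemma 2.1, with $T^x$ constant. Uniqueness follows from Liouville's theorem. The factors are locally constant in $x$ off the walls.

If $x$ is a wall, put $J_-^x=J_-^{x-0}$ and $J^x=J^{x+0}$. The middle factor in (2.1) then equals

$$T^{x-0}J^{x-0}(J^{x+0})^{-1}=(J_-^{x-0})^{-1}J_-^{x+0}T^{x+0}.$$

The left side is holomorphic and invertible for $|z|<e^x$, and the right side for $|z|>e^x$. This proves existence.

Conversely, any factorization (2.1) gives the one at $x-0$ with the same left factor, and the one at $x+0$ with the same right factor. This proves uniqueness. $\square$

The construction gives (T3) and the relation $J^{x-0}=W^xJ^x$. Apply uniqueness to (1.1), to the inversion relation, and to condition 3. We obtain (T1), (T4), the first part of (T2), and

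$$J_-^x(z)=J^{-x}(1/z)^{-1},\qquad J^{x+\omega}(z)=A_1J^x(pz)A_1^{-1}.$$

The last formula shows that $J^{x+m\omega}\to1$ as $m\to\infty$. Hence (1.3) and (1.4) hold. It remains to prove (1.2).

### 2.2. A vector bundle on a toric surface

Let $\mathbb T=(\mathbb C^*)^3/\mathbb C^*$, with homogeneous coordinates $z_1,z_2,z_3$. Let $X$ be the closure of $\mathbb T$ in $(\mathbb P^1)^3$ under the map $(z_1/z_2,\,z_2/z_3,\,z_1/z_3)$. This is the blow-up of $\mathbb P^2$ at three points, and $X\setminus\mathbb T$ is a hexagon of rational curves.

The vertices of the hexagon correspond to orderings $\pi=(ijk)$ of $1,2,3$. The vertex $\pi$ is the origin of an affine chart with coordinates $z_i/z_j$, $z_j/z_k$. Two vertices are adjacent when the orderings differ by a transposition of neighbors.

Define meromorphic matrices $g_\pi$ on $\mathbb T$ as follows. Put $g_{123}=1$. If $i,j$ occupy positions $m,m+1$ in $\pi$, and $\pi'$ is obtained by exchanging them, put

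$$g_{\pi'}=\check R_m(z_i/z_j)\,g_\pi.\tag{2.2}$$

This is consistent by condition 1.

Let $\mathbf x=(x_1,x_2,x_3)$ be a point such that no difference $x_{ij}=x_i-x_j$ is a wall. Put $t_i=\log|z_i|-x_i$. For small $\varepsilon>0$, cover $X$ by the bidiscs

$$O_{ijk}=\{t_i-t_j<\varepsilon,\ t_j-t_k<\varepsilon\}.$$

The matrix $g_{\pi'}g_\pi^{-1}$ is a product of factors $\check R_m(z_i/z_j)$ over the pairs that are ordered differently in $\pi$ and $\pi'$. For these pairs, $|t_i-t_j|<2\varepsilon$ on $O_\pi\cap O_{\pi'}$. Hence $g_{\pi'}g_\pi^{-1}$ is holomorphic and invertible there. These transition functions define a holomorphic vector bundle $\mathcal E(\mathbf x)$ on $X$. Set

$$n(\mathbf x)=\int_X\mathrm{ch}_2\,\mathcal E(\mathbf x).$$

**Lemma 2.3.** *We have $n(\mathbf x)\le0$. If $n(\mathbf x)=0$, then $\mathcal E(\mathbf x)$ is trivial.*

*Proof.* By Lemma 2.1, $\mathcal E=\mathcal E(\mathbf x)$ is trivial on each side of the hexagon. The sides generate $H_2(X)$, so $c_1(\mathcal E)=0$.

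Consider the map $\phi=z_1/z_2:X\to\mathbb P^1$. Its fiber over $0$ is a union of two adjacent sides, so $\mathcal E$ is trivial on this fiber and has no $H^1$ there. It follows that $\mathcal E$ is trivial on the general fiber. Thus $\mathcal F=\phi_*\mathcal E$ is a vector bundle of rank $N$, and $R^1\phi_*\mathcal E$ has finite length $\ell$. The Riemann–Roch theorem gives

$$N+n(\mathbf x)=\chi(\mathcal E)=N+\deg\mathcal F-\ell.$$

One of the sides $D$ is a section of $\phi$. Restriction to $D$ gives a map $\mathcal F\to\mathcal E|_D\cong\mathcal O^N$, which is generically an isomorphism. Hence $\deg\mathcal F\le0$ and $n(\mathbf x)\le0$.

If $n(\mathbf x)=0$, then $\deg\mathcal F=0$, and $\mathcal F$ is trivial. The map $\phi^*\mathcal F\to\mathcal E$ is generically an isomorphism. Its determinant has no zeros, because $c_1(\mathcal E)=0$. $\square$

### 2.3. The Chern number as a period

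Number the vertices of the hexagon cyclically by $k\in\mathbb Z/6$, starting with $123$. Put

$$\theta_k=g_k^{-1}dg_k,\qquad \xi=\sum_k\operatorname{tr}(\theta_k\wedge\theta_{k+1}).$$

Then $\xi$ is a meromorphic 2-form on $\mathbb T$ which does not depend on $\mathbf x$. It is holomorphic near the compact torus $\mathbb T_{\mathbf x}=\{t_1=t_2=t_3\}$.

**Lemma 2.4.** *We have $n(\mathbf x)=\pm\frac1{8\pi^2}\int_{\mathbb T_{\mathbf x}}\xi$, where the sign does not depend on $\mathbf x$.*

*Proof.* Choose a partition of unity $\chi_k$ subordinate to the cover and invariant under the compact torus. On $\mathbb T$, the $\chi_k$ are functions on the plane $\mathbb R^3/\mathbb R$ with coordinates $t_i$.

Use this partition to average the trivial connections in the six frames. In the frame $123$ the result is $d+\sum\chi_k\theta_k$. Its curvature $\Theta$ is $\sum d\chi_k\wedge\theta_k$ plus a form of type $(2,0)$. Since $\dim X=2$,

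$$\operatorname{tr}\Theta^2=-\sum_{k,l}d\chi_k\wedge d\chi_l\wedge\operatorname{tr}(\theta_k\wedge\theta_l).$$

Outside a small disc about the origin of the plane, at most two of the $\chi_k$ are nonzero, and these two are adjacent. Hence $d\chi_k\wedge d\chi_l$ is supported in this disc. Over the disc, $\operatorname{tr}(\theta_k\wedge\theta_l)$ is holomorphic, so its integral over the angular variables is independent of $t$.

By the Stokes formula, $\int d\chi_k\wedge d\chi_l=\oint\chi_k\,d\chi_l$. For a suitable orientation this equals $\pm1/2$ when $l=k\pm1$, and $0$ otherwise. The Lemma follows from $\mathrm{ch}_2=-\operatorname{tr}\Theta^2/8\pi^2$. $\square$

### 2.4. Vanishing of the Chern number

Choose bases in which $A$ is diagonal. Let $\Xi$ be the group generated by the finitely many eigenvalues of $A$ that occur in our block. In this section we replace $p$ and $A$ by a common power, so that $\Xi$ is torsion-free.

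Call a meromorphic function on $\mathbb T$ *multiplicative* if each substitution $z_i\mapsto z_i/p$ multiplies it by an element of $\Xi$. The entries of $\check R_m(z_i/z_j)$ are multiplicative.

Let $C=\mathbb C^*/p^{\mathbb Z}$. The multiplicative functions span a ring $\mathfrak A$, graded by a finitely generated free abelian group of multipliers. Its nonzero homogeneous elements are invertible. So $\mathfrak A$ is a Laurent polynomial ring over the function field of $C\times C$, and its units are the nonzero multiplicative functions. Similarly, the multiplicative functions of $z_i/z_j$ span a Laurent polynomial ring $\mathfrak A_{ij}$ over the function field of $C$.

We use two facts about a Laurent polynomial ring over a field. Its stable special linear group is generated by elementary matrices, and its group $K_2$ is generated by the Steinberg symbols $\{f,g\}$ of units. Both follow from the case of a field [M] and the fundamental theorem $K_n(B[t^{\pm1}])=K_n(B)\oplus K_{n-1}(B)$ for regular Noetherian rings $B$ [W].

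**Lemma 2.5.** *The form $\xi$ is an integer linear combination of forms $d\log f\wedge d\log g$, with $f$ and $g$ multiplicative.*

*Proof.* The formula

$$c(g,h)=\operatorname{tr}(g^{-1}dg\wedge dh\,h^{-1})$$

defines a 2-cocycle on $GL(\mathfrak A)$ with values in meromorphic 2-forms. Let $\widehat G$ be the corresponding central extension, and put $\hat g=(g,0)$.

Let $a_k=g_{k+1}g_k^{-1}$. Then $c(a_k,g_k)=\operatorname{tr}(\theta_{k+1}\wedge\theta_k)$, so

$$\hat a_5\hat a_4\cdots\hat a_0=(1,-\xi).$$

Replacing each $a_k$ by $a_k\oplus(\det a_k)^{-1}$ changes $\xi$ by a form of the required kind. So we may assume that $\det a_k=1$.

Each $a_k$ is then a product of elementary matrices over one of the rings $\mathfrak A_{ij}$. The cocycle vanishes on $GL(\mathfrak A_{ij})$, since these matrices depend on one variable. Hence $\hat a_k$ is the product of the lifts of these elementary matrices.

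The cocycle also vanishes on the unitriangular matrices, for any ordering of the basis. Each Steinberg relation lies in one such subgroup. Therefore the lifts of elementary matrices define a homomorphism from the Steinberg group of $\mathfrak A$ to $\widehat G$, and $(1,-\xi)$ is the image of an element of $K_2(\mathfrak A)$.

Finally, $\{f,g\}$ is the commutator of lifts of $\operatorname{diag}(f,f^{-1},1)$ and $\operatorname{diag}(g,1,g^{-1})$. Its image in $\widehat G$ is $(1,\,2\,d\log f\wedge d\log g)$. $\square$

**Proposition 2.6.** *All the bundles $\mathcal E(\mathbf x)$ are trivial.*

*Proof.* Let $\alpha$ be a nonzero holomorphic 2-form on $C\times C$, and let $f,g$ be nonzero multiplicative functions. Their multipliers have absolute value $1$. Hence $\log|f|^2$ and $d\log g$ are defined on $C\times C$. Off the divisors of $f$ and $g$,

$$d\log f\wedge d\log g\wedge\bar\alpha=d\big(\log|f|^2\,d\log g\wedge\bar\alpha\big).$$

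Pass to a blow-up on which these divisors have normal crossings. There the left side is integrable. The integral of $\log|f|^2\,d\log g\wedge\bar\alpha$ over the boundary of a $\delta$-neighborhood of the divisors is $O(\delta|\log\delta|)$. So the left side has integral zero.

By Lemma 2.5, $\int_{C\times C}\xi\wedge\bar\alpha=0$. By Fubini's theorem and Lemma 2.4, this says that

$$\int_0^\omega\!\!\int_0^\omega n(\mathbf x)\,dx_{12}\,dx_{23}=0.$$

The function $n$ is periodic, and is locally constant off the walls. By Lemma 2.3 it is nonpositive. Hence it vanishes, and Lemma 2.3 completes the proof. $\square$

### 2.5. Proof of equation (1.2)

Now let $\mathbf x\in\mathbb R^3$ be arbitrary. Take $0<\varepsilon\ll\delta\ll1$. For each ordering $\pi$, define $\mathbf x^\pi$ by $x_i^\pi=x_i-m\delta$, where $m$ is the position of $i$ in $\pi$. Thus $x^\pi_{ij}$ is slightly larger than $x_{ij}$ when $i$ precedes $j$.

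Using the frame $123$, regard sections of $\mathcal E(\mathbf x^\pi)$ as meromorphic vector functions on $\mathbb T$. By Proposition 2.6 there is a matrix $\Phi_\pi$ whose columns form a global frame. We normalize it by $g_\pi\Phi_\pi=1$ at the vertex $\pi$.

Let $\pi,\pi',i,j,m$ be as in (2.2). We claim that

$$\Phi_{\pi'}^{-1}\Phi_\pi=T^{x_{ij}}_m(e^{-x_{ij}}z_i/z_j).\tag{2.3}$$

The points $\mathbf x^\pi$ and $\mathbf x^{\pi'}$ can be separated only by a wall for the pair $i,j$. Therefore the two bundles coincide wherever $\log|z_i/z_j|$ is not close to $x_{ij}$. This region is a union of complete fibers of the map $z_i/z_j:X\to\mathbb P^1$. The left side of (2.3) is holomorphic on these fibers, hence constant on each of them. So it depends only on $z_i/z_j$.

We may thus compute it on the side of the hexagon joining $\pi$ and $\pi'$. On this side,

$$g_\pi\Phi_\pi=(J^{x_{ij}+0})_m^{-1},\qquad g_{\pi'}\Phi_{\pi'}=(J_-^{x_{ij}-0})_m.$$

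Now (2.3) follows from (2.1) and (2.2).

The product of the left sides of (2.3) around the hexagon is $1$. This is equation (1.2). We have shown that every unitary elliptic R-matrix has the form (1.4) for a trigonometric family.

### 2.6. The inverse construction

Let $T^x$ be a trigonometric family. Now a wall means a value of $x$ for which $T^x$ is not constant. By (T2) and (T3), the function

$$\check R(z)=J^{-x}(1/z)^{-1}T^x(e^{-x}z)J^x(z)\tag{2.4}$$

does not depend on $x$. It satisfies the inversion relation and conditions 2 and 3. Formula (2.4) is a factorization as in Proposition 2.2, so $\check R$ determines the family. It remains to prove (0.1).

For $\mathbf x$ off the walls, define unitary matrices $g_\pi(\mathbf x)$ by (2.2), with the constants $T^{x_{ij}}$ in place of $\check R(z_i/z_j)$.

Consider a path in the $\mathbf x$-space that crosses one wall at a time. Suppose that $x_{ij}$, with $i<j$, increases through a wall $a$. To this crossing assign the operator

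$$g_\pi(\mathbf x)^{-1}\,W^a_m(z_i/z_j)\,g_\pi(\mathbf x),\tag{2.5}$$

where $i,j$ occupy positions $m,m+1$ in $\pi$. The matrix $g_\pi(\mathbf x)$ is the same on both sides of the wall. By (1.2), the two possible choices of $\pi$ give the same operator. Assign the inverse operator to the opposite crossing.

The product of these operators along a path, taken from left to right, depends only on the endpoints. It suffices to check this near a point $\mathbf x$ where walls meet. Define $G_\pi$ by (2.2), with $T^{x_{ij}}(e^{-x_{ij}}z_i/z_j)$ in place of $\check R(z_i/z_j)$. Put $H_\pi=g_\pi(\mathbf x^\pi)^{-1}G_\pi$. Then the operator (2.5) for the passage from $\mathbf x^{\pi'}$ to $\mathbf x^\pi$ equals $H_{\pi'}H_\pi^{-1}$. So the product around $\mathbf x$ is $1$.

Fix $\mathbf x$ off the walls. Let $\mathbf J_{123}$ be the limit of the product along a path from $\mathbf x$, as $x_{12},x_{23}\to+\infty$ at the endpoint. The limit exists because (2.5) is $1+O(e^{-a})$. Define $\mathbf J_\pi$ for the other orderings by relabeling the variables.

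To compare $\mathbf J_{123}$ and $\mathbf J_{213}$, use paths on which first $x_3\to-\infty$. This gives

$$\mathbf J_{123}=Y\,J_1^{x_{12}}(z_1/z_2),\qquad \mathbf J_{213}=T_1^{x_{12}}\,Y\,(T_1^{x_{12}})^{-1}J_1^{x_{21}}(z_2/z_1),$$

with the same operator $Y$. By (2.4),

$$\mathbf J_{213}^{-1}\,T_1^{x_{12}}\,\mathbf J_{123}=\check R_1(z_1/z_2).$$

Sending first $x_1\to+\infty$, we get in the same way

$$\mathbf J_{132}^{-1}\,T_2^{x_{23}}\,\mathbf J_{123}=\check R_2(z_2/z_3).$$

These identities hold after any relabeling. The constants $T^{x_{ij}}$ satisfy (1.2), so $\check R$ satisfies (0.1). Theorem 1.1 is proved. $\square$

### 2.7. Proof of Theorem 1.2

The condition on the poles means that $T^x$ is constant for $x\notin\omega\mathbb Z$. Such a family is determined by $T=T^0$. Conditions (T2)–(T4) imply (1.5).

Conversely, given $T$, put $T^{k\omega}=A_2^kTA_1^{-k}$, and define the other $T^x$ by (T3). This is consistent by (1.5). We have

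$$T^{(k-l)\omega}=A_1^lA_2^k\,T\,A_1^{-k}A_2^{-l},$$

so (T2) holds for $x,y\in\omega\mathbb Z$.

In general, write $x_i=k_i\omega+\epsilon_i$ with $0\le\epsilon_i<\omega$. Replace $z_i$ by $t^{\epsilon_i}z_i$ in the relations for the points $k_i\omega$, and let $t\to+\infty$. This gives (T2) for the points $x_i$, and proves part 1.

Put $J=J^0$ and $u=\log z$. By (1.3),

$$J(z)A_1=A_1T(0)^{-1}T(pz)J(pz).$$

Thus $\Psi_0=J(z)A_1^{u/\omega}$ is a fundamental solution of (1.6) normalized at $0$. Put $\Psi_\infty=T(z)^{-1}J(1/z)A_2^{u/\omega}$. By (1.4),

$$\Psi_\infty^{-1}\Psi_0=A_2^{-u/\omega}\,\check R(z)\,A_1^{u/\omega}.$$

The right side is invariant under $u\mapsto u+\omega$. So $\Psi_\infty$ is a fundamental solution normalized at $\infty$, which proves part 2.

Part 3 follows because (1.5) does not involve $p$, and $J\to1$ as $p\to0$. $\square$

## 3. Proof of Theorem 1.3

### 3.1. The constant terms

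Let $\check R$ be as in Theorem 1.3. Put $R^x(z)=PT^x(z)$ and $K^x=R^x(0)$. Equation (1.2) becomes

$$R^x_{12}(z)R^{x+y}_{13}(zw)R^y_{23}(w)=R^y_{23}(w)R^{x+y}_{13}(zw)R^x_{12}(z).\tag{3.1}$$

By the uniqueness in Proposition 2.2 and by (1.4),

$$[R^x,P]=0,\qquad R^0(1)=P,\qquad R^x(z)\text{ is unitary for real }z.\tag{3.2}$$

The operator $\check R(1/p)$ is proportional to $A^{-1}\otimes A$ and commutes with $P$. Hence $A^2$ is a scalar. Together with (T2)–(T4), this shows that $K^x$ is a step function of $x$, and

$$K^{x-0}=K^x,\qquad K^{x+0}=(K^{-x})^{-1},\qquad R^{x+2\omega}=\mathrm{const}\cdot R^x.\tag{3.3}$$

A *symmetry* of $R^0$ is a unitary operator $g$ on $V$ such that $g\otimes g$ commutes with $R^0(z)$.

**Lemma 3.1.** *For each $y$ there is an orthonormal basis $e_\mu$ of $V$ such that $K^y$ is diagonal in the basis $e_\mu\otimes e_\nu$. For each $\nu$, the operator by which $K^y$ acts on $V\otimes e_\nu$ lies in the identity component of the group of symmetries of $R^0$.*

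*Proof.* Put $a=K^y_{23}$, $b=K^y_{13}$, $c=K^0_{12}$. Setting $x=0$ and $w=0$ in (3.1) gives

$$R^0_{12}(z)\,ba=ab\,R^0_{12}(z).\tag{3.4}$$

In particular $cba=abc$. Conjugating by $P_{12}$, we get $cab=bac$. So $c^2$ commutes with $ab$. Since $-1\notin\Gamma$, the operator $c$ is a polynomial in $c^2$. Thus $c$ commutes with $ab$, and $ab=ba$.

As $b$ is unitary, $a$ also commutes with $b^*$. Hence the operators $(f\otimes1)K^y$, for $f\in(\operatorname{End}V)^*$, generate a commutative $*$-algebra. Since $K^y$ commutes with $P$, this proves the first statement.

By (3.4), the operators in the second statement are symmetries. The ratios of their eigenvalues lie in the torsion-free group $\Gamma$. So each of them, together with the unitary scalars, generates a group with connected closure. $\square$

### 3.2. Admissible families

Let $G$ be either $\{0\}$ or $\mathbb R$. Consider rational functions $R^x(z)$, $x\in G$, with values in $\operatorname{End}(V\otimes V)$, which are holomorphic and invertible at $z=0$. We call this family *admissible* if the following conditions hold.

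1. All $K^x=R^x(0)$ are diagonal in one orthonormal basis $e_\mu\otimes e_\nu$. The ratios of the diagonal entries of each $K^x$ lie in $\Gamma$.
2. Relations (3.1) and (3.2) hold up to scalar factors.
3. If $G=\mathbb R$, then, up to scalar factors, $K^x$ is a step function and (3.3) holds.

For an admissible family, (3.1) and $[R^x,P]=0$ hold exactly. Indeed, taking determinants shows that the scalar factors in these relations are constant. Evaluating at $0$ shows that they equal $1$.

**Proposition 3.2.** *Let $R^x$ be an admissible family, and let $\dim V>1$. Then there is a decomposition of Hilbert spaces $V=M\otimes V'$, where $M$ is a simple $U_q$-module of dimension greater than $1$, with $|q|=1$. Moreover,*

$$R^x=R^x_M\otimes R'^x,$$

*where $R'^x$ is an admissible family on $V'$, and $R_M^0(z)=R_{M,M}(z^k)$ for some $k\ge1$. In addition:*

1. *If $G=\{0\}$, the identity component of the group of symmetries of $R^0$ is commutative.*
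2. *If $G=\mathbb R$, there is $\omega_1>0$ such that $R_M^{m\omega_1}(z)=R_{M^{(m)},M}(z^k)$ for $m\in\mathbb Z$, and $R^x_M$ is constant for all other $x$.*

This implies Theorem 1.3. By Lemma 3.1, $R^0$ alone is an admissible family. By part 1 and Lemma 3.1, all the $K^x$ are diagonal in a common basis. So the whole family is admissible.

Now apply part 2 repeatedly, until the remaining space is one-dimensional. Substitution into (1.3) and (1.4) gives the formula of Theorem 1.3. Each step contributes one factor, with nome $e^{-k\omega_1}$.

Proposition 3.2 is proved in Sections 3.3–3.5.

### 3.3. Skew-primitive operators

Let $V_x$, $x\in G$, be copies of $V$, and let $\mathbb V=\bigoplus V_x$. We consider only operators on $\mathbb V$ that preserve each $V_x$. Let $R(z)$ act on $V_x\otimes V_y$ as $R^{x-y}(z)$, and put $K=R(0)$.

The diagonal entries of $K$ define a bicharacter $K(\cdot,\cdot)$ on the free abelian group generated by the basis of $\mathbb V$. Let $\Lambda$ be the quotient of this group by the intersection of the left and right kernels. Then $\mathbb V$ is graded by $\Lambda$; we call the degrees *weights*.

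For $\beta\in\Lambda$, let $K_\beta$ and $K'_\beta$ act on vectors of weight $\mu$ by $K(\mu,\beta)$ and $K(\beta,\mu)$ respectively. Suppose that $\beta$ is a difference of two weights of the same $V_x$. Then $K_\beta$ and $K'_\beta$ are unitary, with eigenvalues in $\Gamma$. Also,

$$K_\beta=K'_\beta\quad\text{on }V_x,\tag{3.5}$$

because $K^0$ commutes with $P$.

Setting $w=0$ or $z=0$ in (3.1) shows that $R(z)$ commutes with all $K_\beta\otimes K_\beta$ and $K'_\beta\otimes K'_\beta$. So $R(z)$ has weight zero.

Rescale each $R^x$ so that $\operatorname{tr}\big(R^x(z)(K^x)^{-1}\big)$ is constant, and write

$$R(z)=(1+z^kr+\dots)K,\qquad r\ne0.$$

Such a $k$ exists, since $P$ is not diagonal. On each $V_x\otimes V_y$, the operator $r$ is traceless and commutes with $P$. By unitarity, $r^*=-r$.

Let $\mathcal P_\beta$ be the space of operators $E$ of weight $\beta$ such that

$$R(z)\,(z^kE\otimes1+K_\beta^{-1}\otimes E)=(z^kE\otimes K_\beta^{-1}+1\otimes E)\,R(z).\tag{3.6}$$

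Let $\mathcal Q_\beta$ be the space of operators $F$ of weight $-\beta$ such that

$$R(z)\,(F\otimes K'_\beta+z^k\,1\otimes F)=(F\otimes1+z^kK'_\beta\otimes F)\,R(z).\tag{3.7}$$

A *functional of weight $\beta$* is a multiple of a matrix element $E\mapsto\langle e',Ee\rangle$. Here $e,e'$ are basis vectors of one $V_x$, and the weight of $e'$ exceeds that of $e$ by $\beta$.

**Lemma 3.3.** *Let $f$ be a functional of weight $\beta$.*

1. *We have $(1\otimes f)r\in\mathcal P_{-\beta}$ and $(f\otimes1)r\in\mathcal Q_\beta$.*
2. *If $E\in\mathcal P_\gamma$, then $[E,(f\otimes1)r]=f(E)(K'_\gamma-K_\gamma^{-1})$.*
3. *We have $\mathcal P_\beta^*=\mathcal P_{-\beta}$ and $\mathcal Q_\beta^*=\mathcal Q_{-\beta}$.*

*Proof.* The coefficients of $w^k$ and of $z^k$ in (3.1) give

$$R_{12}(z)\big(z^kr_{13}+K_{13}r_{23}K_{13}^{-1}\big)=\big(z^kK_{23}r_{13}K_{23}^{-1}+r_{23}\big)R_{12}(z),$$

$$R_{23}(w)\big(K_{13}r_{12}K_{13}^{-1}+w^kr_{13}\big)=\big(r_{12}+w^kK_{12}r_{13}K_{12}^{-1}\big)R_{23}(w).$$

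Apply $f$ to the third factor of the first identity and to the first factor of the second. This gives part 1.

The coefficient of $z^k$ in (3.6) gives $[1\otimes E,r]=E\otimes(K'_\gamma-K_\gamma^{-1})$, which implies part 2.

For part 3, take adjoints in (3.6) and (3.7) with $z$ real. $\square$

**Lemma 3.4.** *There is $\beta$ with $\mathcal P_\beta\ne0$ and $K(\beta,\beta)\ne1$.*

*Proof.* Suppose that $K(\beta,\beta)=1$ and that $E\in\mathcal P_\beta$ is nonzero on $V_x$. Choose $f$ of weight $\beta$ with $f(E)=1$, and put $F=(f\otimes1)r$.

On $V_x$ we have $[E,F]=K_\beta-K_\beta^{-1}$, and $K_\beta$ commutes with $E$ and $F$. Taking traces on the eigenspaces of $K_\beta$, we get $K_\beta^2=1$. Hence $K_\beta=1$ on $V_x$.

Let $Y$ be the real or the imaginary part of $E|_{V_x}$. Normalize $T=PR^0$ so that $T(1)=1$. By (3.6) and Lemma 3.3,

$$T(z)(z^kY_1+Y_2)=(Y_1+z^kY_2)T(z).$$

Differentiating at $z=1$ gives $[T'(1),Y_1+Y_2]=k(Y_2-Y_1)$. Multiply by $Y_2-Y_1$ and take the trace. We obtain $\operatorname{tr}(Y_2-Y_1)^2=0$, so $Y$ is a scalar. Thus $E$ is a scalar on each $V_x$.

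If the Lemma were false, part 1 of Lemma 3.3 would now show that each block of $r$ has the form $1\otimes F$. Each block is traceless and commutes with $P$, so $r=0$. This is a contradiction. $\square$

### 3.4. Construction of the algebra $U_q$

Choose $\beta$ as in Lemma 3.4 and a nonzero $E_1\in\mathcal P_\beta$. Let $S$ be the set of $x$ for which $E_1$ is nonzero on $V_x$. The construction is invariant under translations of $G$, so we may assume $0\in S$. Choose $f$ of weight $\beta$ with $f(E_1)=1$, and set

$$F_1=-(f\otimes1)r,\qquad E_0=E_1^*,\qquad F_0=-F_1^*,\qquad L=K_\beta^{-1},\qquad q^2=K(\beta,\beta)^{-1}.$$

Since $q^2\in\Gamma\setminus\{1\}$, the number $q$ has absolute value $1$ and is not a root of unity.

Suppose first that $x\notin S$. Lemma 3.3 gives

$$K'_\beta=K_\beta^{-1}\quad\text{on }V_x.\tag{3.8}$$

In this case $V_x$ has no nonzero operator of weight $\pm\beta$. Otherwise (3.5) would give $L^2=1$ on $V_x$, whereas conjugation by $L^2$ multiplies such an operator by $q^{\pm4}$. In particular, $E_i$ and $F_i$ vanish on $V_x$.

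Now let $x\in S$. By Lemma 3.3 and (3.5), the relations displayed in Section 1.4 hold on $V_x$. We shall use the following fact.

$(*)$ *If an operator $Y$ on $V_x$ commutes with $F_1$, and $LYL^{-1}=q^mY$ for an integer $m>0$, then $Y=0$.*

Indeed, a nonzero $Y$ would be a lowest weight vector of positive weight in the finite-dimensional $U_q(sl_2)$-module $\operatorname{End}V_x$.

The Serre element of degree three in $E_1$ and one in $E_0$ commutes with $F_1$, by the usual computation. Its weight is $q^4$, so it vanishes by $(*)$. The other Serre relations follow by exchanging the indices and taking adjoints. Thus $V_x$ is a $U_q$-module. It is semisimple, because the image of $U_q$ is closed under adjoints.

If $E\in\mathcal P_\beta$ and $f(E)=0$, then $E$ commutes with $F_1$, so $E=0$ by $(*)$. Hence $\mathcal P_\beta=\mathbb CE_1$. Using $r^*=-r$, we conclude that

$$\text{the components of }r\text{ of weights }(\beta,-\beta),\ (-\beta,\beta)\text{ are }-E_1\otimes F_1,\ -E_0\otimes F_0.\tag{3.9}$$

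For $x,y\in S$, relations (3.6) and (3.7) say that $PR^{x-y}(z)$ is a homomorphism of modules

$$V_x(z^k)\otimes V_y\to V_y\otimes V_x(z^k).\tag{3.10}$$

Since $-1\notin\Gamma$, a simple module and its sign twist cannot both occur in $V_0$. By the results of [CP] recalled in Section 1.4, $R^0(z)$ therefore preserves the tensor product of any two isotypic components of $V_0$. But $R^0(1)=P$ in a suitable normalization, so there is only one component. Thus

$$V_0=M\otimes V',\qquad R^0(z)=R_{M,M}(z^k)\otimes R'^0(z),$$

where $M$ is simple and $\dim M>1$.

From now on, $L$ denotes the restriction of $K_\beta^{-1}$ to $V_0=V$. Write $L=q^h$, where the eigenvalues of $h\in\operatorname{End}M$ differ by even integers.

### 3.5. End of the proof of Proposition 3.2

**The set $S$.** Let $G=\mathbb R$. Let $L(x)$ be the operator on $V$ given by the restriction of $K_\beta^{-1}$ to $V_x$. By (3.3), $L(x)$ is a left-continuous step function of period $2\omega$. Since $\beta$ is a difference of weights of $V_0$, (3.3) also shows that $K'_\beta$ acts on $V_x$ as $L(x+0)$. So (3.5) and (3.8) give

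$$L(x+0)=L(x)^{-1}\ \ (x\in S),\qquad L(x+0)=L(x)\ \ (x\notin S).$$

Thus $L(x)=L^{\pm1}$, and $S$ is the set of jumps of this function. In particular, $S$ is discrete and periodic. Let $\omega_1$ be its least positive element. Then $L(\omega_1)=L^{-1}$.

Let $\tilde E$ act on $V_x$ as $E_1$ acts on $V_{x+\omega_1}$. Then $\tilde E^*$ lies in some $\mathcal P_\gamma$. On $V_0$ it is nonzero and satisfies $L\tilde E^*L^{-1}=q^2\tilde E^*$. If $\gamma\ne\beta$, it commutes with $F_1$, which contradicts $(*)$. Hence $\tilde E=aE_0$ for a scalar $a$, and $S=\omega_1\mathbb Z$.

Translation by $2\omega_1$ multiplies $E_1$ by $|a|^2$. The block of $r$ on $V_x\otimes V_0$ is periodic in $x$, so (3.9) gives $|a|=1$. Multiplying $E_1$ and $F_1$ by opposite phases, we may assume $a=1$. By (3.9), translation by $\omega_1$ then exchanges $(E_1,F_1)$ with $(E_0,F_0)$.

Therefore $V_{m\omega_1}=M^{(m)}\otimes V'$, and (3.10) gives

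$$R^{m\omega_1}(z)=R_{M^{(m)},M}(z^k)\otimes R'^{m\omega_1}(z).$$

**The other values of $x$.** Let $x\notin\omega_1\mathbb Z$. The operator $R^x$ commutes with $L(x+t)\otimes L(t)$ for every $t$. As $t$ varies, the two exponents are sometimes equal and sometimes opposite. Hence $R^x$ commutes with $h\otimes1$ and $1\otimes h$.

Write $L(x)=L^\epsilon$. On $V_x\otimes V_0$, relations (3.6) and (3.7) reduce to

$$R^x(L_i^\epsilon\otimes E_i)=(1\otimes E_i)R^x,\qquad R^x(1\otimes F_i)=(L_i^\epsilon\otimes F_i)R^x.$$

The operator $R^x_M=q^{-\epsilon h\otimes h/2}$ satisfies the same relations. So $(R^x_M)^{-1}R^x$ commutes with $\operatorname{End}M$ in the second factor. It commutes with $P$, and hence with $\operatorname{End}M$ in the first factor. Thus $R^x=R^x_M\otimes R'^x$, which proves part 2.

**Admissibility of $R'^x$.** Let $G$ be $\{0\}$ or $\mathbb R$. Relations (3.1)–(3.3) pass to tensor factors, up to scalars. The highest weight space of $M$ is one-dimensional. So $V'$ is identified with an eigenspace of $L$ in $V$, which is spanned by basis vectors. Under this identification, $R'^x(0)$ is proportional to the restriction of $K^x$. Hence the family $R'^x$ is admissible.

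**Symmetries.** Let $G=\{0\}$, and let $g$ lie in the identity component of the group of symmetries. Since $g\otimes g$ commutes with $K^0$, the operator $g$ permutes the weight spaces. By connectedness it preserves each of them.

By (3.9), conjugation by $g$ multiplies $E_1$ and $F_0$ by a phase $\lambda$, and multiplies $E_0$ and $F_1$ by $\lambda^{-1}$. So, up to a scalar, $g=\lambda^{h/2}\otimes g'$. Here $g'$ lies in the identity component of the group of symmetries of $R'^0$. Part 1 follows by induction on $\dim V$.

Proposition 3.2 and Theorem 1.3 are proved. $\square$

## Appendix: Open problems

In Sections 2.1–2.5, the unitarity of $\check R$ is used only for (T1) and for the triviality of the bundles in Lemma 2.1. For a non-unitary solution these bundles may have nonzero degree, so circles would have to be replaced by other contours.

**Problem 1.** *Find the analogue of Theorem 1.1 for non-unitary elliptic solutions.*

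**Problem 2.** *Classify unitary trigonometric families of vertex type without the symmetry and genericity assumptions, and those of face type on finite graphs.*

By Theorem 1.1, Problem 2 is equivalent to the classification of the corresponding unitary elliptic R-matrices.
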